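\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\law}{\mathrm{law}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\err}{\mathfrak{R}}
\newcommand{\loc}{\mathcal{E}^{\mathrm{loc}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\est}{\hat\theta}
\newcommand{\mypar}[1]{\smallskip\noindent\emph{#1}}

\title{Instance-Optimal Differentially Private Estimation\\ of Arbitrary Functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

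\begin{document}
\maketitle

\begin{abstract}
With $N$ samples and strong $\eps$-differential privacy, the local minimax rate at a distribution is the amount by which the parameter can move in a total variation ball of radius about $1/(N\eps)$. We show that for every bounded real-valued functional, one private estimator attains this rate at all distributions, up to a logarithmic factor in sample size and an additive term equal to the non-private minimax error with about $\sqrt{\eps}N$ samples. This follows from a general transformation, valid in any norm on $\R^d$, from estimators that tolerate perturbations of the \emph{population} to estimators with pure differential privacy. Up to logarithms, it multiplies the sample size by $\sqrt{d/\eps}$, the square root of the overhead of subsample-and-aggregate. We prove that this overhead and the size of the perturbation are both optimal.
\end{abstract}

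\section{Introduction}

Differential privacy \citep{DMNS} limits the effect that one record can have on an estimate. The statistical price of this limit depends on the population, and a good estimator should take advantage of an easy population without being told about it. \citet{MSU} formalized this goal through the \emph{local minimax rate}, the difficulty of the hardest two-point subproblem at a distribution $P$. They showed that with $N$ samples and $\eps=O(1/\sqrt N)$, the local rate of a parameter $\theta$ is given by the modulus
\[
\omega(P,\eta)=\sup\{|\theta(Q)-\theta(P)| : \TV(P,Q)\le\eta\}\qquad\text{at}\qquad \eta=\Theta\bigl(1/(N\eps)\bigr).
\]

The local rate is a lower bound. The main question of \citet{MSU} is that of \emph{uniform achievability}: when does a single private estimator attain it at every $P$? They constructed such an estimator for regular one-parameter exponential families, and a nearly optimal one for tail decay rates. Both constructions use the explicit form of the optimal tests in the model.

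We address the question with no structural assumption on the model, the functional or the data universe. The modulus $\omega$ is also a classical lower bound on bias in robust statistics \citep{DL88}, and every private estimator remains accurate when the population is perturbed by about $1/(N\eps)$ in total variation. We show that this necessary condition, which does not mention privacy, is also sufficient, and we determine how many additional samples the converse costs. We provide:
\begin{itemize}
\item Uniform achievability for every bounded real-valued functional, up to a logarithmic factor in sample size and the non-private error with about $\sqrt\eps N$ samples.
\item A transformation of any estimator with values in $\R^d$ into an $\eps$-differentially private one. It relates the private rates achievable in an arbitrary model to the non-private rates achievable under contamination, instance by instance.
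\item Lower bounds showing that the sample overhead of this transformation is optimal up to one logarithm, and that the amount of contamination is optimal up to a constant.
\end{itemize}

\mypar{Deleting Records and Perturbing the Population (Section~\ref{sec:deletion}).}
Privacy concerns changes to a dataset, while the local rate concerns changes to a distribution. The former are more powerful, because they can depend on the sample. Our main technical result bounds the difference. Suppose an adversary inspects $N$ samples and deletes $k$ of them, and a statistic is then computed on $n$ random survivors. If $N\gtrsim n\sqrt k\ln(2k)+k$, the adversary can do little more than it could by moving the population a distance $O(k/N)$ before the sample is drawn. Splitting the data into blocks would require $N\gtrsim nk$.

\mypar{Estimation of Arbitrary Functionals (Section~\ref{sec:main}).}
Let $\theta$ be any bounded real functional on all distributions, and let $e_n$ be its non-private minimax error with $n$ samples. Up to constants and logarithmic factors in the arguments, our estimator has error at most
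\begin{equation}\label{eq:informal}
\omega\Bigl(P,\frac1{N\eps}\Bigr)+e_{\sqrt\eps N}\qquad\text{at every }P .
\end{equation}
The first term is the local lower bound. If $e_n\to0$, the second term vanishes as $N$ grows with $N\eps$ fixed. For comparison, subsample-and-aggregate gives error $e_{\eps N}$, which does not improve in that limit and typically exceeds the local rate by a polynomial factor. In $d$ dimensions we prove the same bound with $\eps/d$ in place of $\eps$.

\mypar{Lower Bounds (Section~\ref{sec:lower}).}
We construct estimation problems in which the answer is hidden in pairs of records. No small perturbation of the population can remove or forge these pairs, but a sample contains few of them. These problems force the square-root overhead. They also show that a general transformation must pay a factor $d+\ln\ln(1/\alpha)$ in the radius of the perturbation, where $\alpha$ is the finest accuracy sought.

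Our estimators are not computationally efficient. The bound \eqref{eq:informal} need not be tight when its second term dominates. For $d>1$, our radius is optimal over problems, but we do not give a matching lower bound at each instance.

\subsection{Related Work}

\mypar{Local Minimax Rates.}
Moduli of continuity were developed by \citet{DL91}, and under local differential privacy by \citet{DR} and \citet{RS}. The central-model theory of \citet{MSU} builds on the optimal simple tests of \citet{CKMSU}. The achievability results in this line rely on convexity or on parametric structure.

\mypar{Black-Box Privatization.}
Subsample-and-aggregate \citep{NRS,Smith} evaluates an estimator on blocks of at most about $\eps N$ records. \citet{SS} use larger, overlapping blocks, at the price of a union bound over them. \citet{AD}, \citet{FDY} and \citet{LRSS} bound the error by the sensitivity of a statistic near the observed dataset. Our mechanism uses their inverse-sensitivity and deletion-based scores; the new issue is to control that sensitivity by a population quantity. A square-root dependence on $\eps$ was known for particular problems such as identity testing \citep{ASZ}. \citet{Afzali} give a black-box reduction for the different task of learning a distribution in total variation.

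\mypar{Robustness and Privacy.}
The connection goes back to \citet{DworkLei}. The general reductions of \citet{HKMN} and \citet{AUZ} require robustness to an \emph{adaptive} adversary, who sees the sample. This is strictly stronger than robustness to an \emph{oblivious} change of the population \citep{CHLLN}. The closest result to Section~\ref{sec:deletion} is due to \citet{BV}, answering a question of \citet{BLMT}. For deletions, they show that adaptive and oblivious adversaries are equivalent after subsampling when $N=\Omega(n^4)$, and they prove a nearly quadratic lower bound at constant corruption rates. Their theorem can be combined with that of \citet{LRSS} to obtain private estimators, but the resulting sample size improves on subsample-and-aggregate only for $\eps\ll n^{-3}$. Our bound gives a polynomial improvement for every small $\eps$. In exchange, our oblivious adversary has a budget larger by a constant factor and may add mass as well as remove it.

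\mypar{Techniques.}
Our proof begins with the entropy proof of the finite de Finetti theorem \citep{RT,BGK}. The rest draws on the use of gradient complexity in nonlinear large deviations \citep{CD,Eldan} and on chaining of mutual information \citep{AAV}. The lower bound combines a birthday argument, as in \citet{BV}, with the use of certificates to separate tolerant from ordinary testing \citep{FF}.

\section{Local Estimation Rates and Contamination}\label{sec:prelim}

\subsection{Local Estimation Rates}

Let $\Delta(\chi)$ denote the distributions on a measurable space $\chi$, and fix a norm on $\R^d$. Estimators are measurable and may be randomized. An estimator $M:\chi^N\to\R^d$ is \emph{$\eps$-DP} if $\Pr[M(x)\in E]\le e^\eps\Pr[M(x')\in E]$ for all events $E$ and all datasets $x,x'$ that differ in one record. We assume $0<\eps\le1$ throughout.

The error of an estimator $\est:\chi^n\to\R^d$ for a target $t$, and its error under $\eta$-contamination, are
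\[
\err_n(\est,P,t)=\min\Bigl\{\rho\ge 0:\Pr_{X\sim P^n}\bigl[\|\est(X)-t\|\le\rho\bigr]\ge\tfrac34\Bigr\},\qquad
\err_n^\eta(\est,P,t)=\sup_{Q:\,\TV(P,Q)\le\eta}\err_n(\est,Q,t).
\]
The supremum ranges over all of $\Delta(\chi)$, and the data are i.i.d.\ in both definitions. Given a model $\cP\subseteq\Delta(\chi)$ and a functional $\theta:\cP\to\R^d$, we omit $t$ when $t=\theta(P)$. The local minimax rate of \citet{MSU} and the total variation modulus are
\begin{align*}
\loc_N(P)&=\sup_{Q\in\cP}\ \inf_{M\ \eps\text{-DP}}\max\{\err_N(M,P),\err_N(M,Q)\},\\
\omega(P,\eta)&=\sup\{\|\theta(Q)-\theta(P)\|:Q\in\cP,\ \TV(P,Q)\le\eta\}.
\end{align*}

\subsection{Private Estimators Tolerate Contamination}

The following facts are standard; see \citet{MSU} and \citet{AUZ} for closely related statements.

\begin{proposition}\label{prop:converse}
\textup{(a)} $\loc_N(P)\ge\frac12\omega\bigl(P,1/(2N\eps)\bigr)$.

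\textup{(b)} For every $\eps$-DP estimator $M$ on $N$ samples, there is an estimator $\est$ on $3N$ samples with $\err_{3N}^{\eta}(\est,P,t)\le3\,\err_N(M,P,t)$ for all $P$ and $t$, where $\eta=1/(20N\eps)$.
\end{proposition}

\begin{proof}
If $\varphi\ge0$ and $\sup\varphi\le e^\eps\inf\varphi$, then $\E_Q\varphi\le(1+2\eps\,\TV(P,Q))\,\E_P\varphi$. Applying this to one record at a time gives
\[
\Pr_{Q^N}[M\in E]\le e^{2N\eps\,\TV(P,Q)}\Pr_{P^N}[M\in E].
\]
In (a) the factor is at most $e<3$. Hence two balls that have probability at least $3/4$ under $P$ and under $Q$, respectively, must intersect.

For (b), let $\rho=\err_N(M,P,t)$. Run $M$ on three disjoint blocks and return a member of the closest pair of outputs. Under $Q$, each output is farther than $\rho$ from $t$ with probability at most $e^{0.1}/4<0.28$. So with probability at least $3/4$, two outputs are within $\rho$ of $t$. The closest pair is then within $2\rho$ of each other and includes one of these two.
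\end{proof}

\section{Deleting Records and Perturbing the Population}\label{sec:deletion}

For $x\in\chi^N$ and $S\subseteq[N]$, let $x_{-S}$ be the dataset with the records indexed by $S$ removed. For a measurable $f:\chi^n\to[0,1]$, write $F(Q)=\E_{Q^n}f$. Let $U_f(z)$ be the average of $f$ over ordered $n$-tuples of records at distinct positions in the dataset $z$.

\begin{theorem}[Adaptive Deletions]\label{thm:deletion}
For every $\gamma\in(0,1)$ there is a constant $C_\gamma$ with the following property. Let $f:\chi^n\to[0,1]$ and $P\in\Delta(\chi)$, let $k$ be an integer, let $1\le b\le k$, and suppose that
\[
N\ge C_\gamma\bigl(n\sqrt k\ln(2k)+nb+k\bigr).
\]
Then with probability at least $1-e^{-b}$ over $X\sim P^N$,
\[
\max_{|S|\le k}U_f(X_{-S})\ \le\ \gamma+\sup\{F(Q):\TV(P,Q)\le C_\gamma k/N\}.
\]
\end{theorem}

We outline the argument here and give the proof in Appendix~\ref{app:deletion}. Conditioning on a block of the surviving records makes the other survivors nearly i.i.d.\ from a random distribution $A$ with $\E\,\KL(A\|P)=O(k/N)$. This step costs $O(n\sqrt k/N)$. It is not enough, because $A$ may be at total variation distance $\sqrt{k/N}$ from $P$. For example, the adversary can use its deletions to encode $k$ bits about the sampling noise in the other records. Stopping here would replace $1/(N\eps)$ by $1/\sqrt{N\eps}$ in \eqref{eq:informal}.

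The main step shows that this excess distance does not help the adversary. We replace $F$ by an envelope that is Lipschitz in total variation and differentiate the envelope along the segment from $P$ to $A$. Its gradient is bounded and can be estimated from samples of a distribution close to $P$. Such samples carry little information about the original data, so the gradient is nearly uncorrelated with the sampling noise.

\section{Arbitrary Functionals: Achievable Rates and Uniform Achievability}\label{sec:main}

We take targets in the unit ball, which is a matter of scaling, and fix a finest accuracy $\alpha\in(0,1/4]$. Define
\[
K=\frac{d\ln(1/\alpha)}{\eps},\qquad h=\frac{d+\ln\ln(1/\alpha)}{\eps},\qquad J=\lceil K/h\rceil .
\]
Since $1+\ln x<x$ for $x>1$, we have $1\le h<K$ and $J\ge2$. Up to a constant, $K$ is the number of blocks used by subsample-and-aggregate at this accuracy under pure privacy.

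\begin{theorem}[From Contamination to Privacy]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $\est:\chi^n\to\R^d$ be any estimator, and let $N\ge C\bigl(n\sqrt K\ln(2K)+K\bigr)$. Then there is an $\eps$-DP estimator $M:\chi^N\to\R^d$ such that for every $P\in\Delta(\chi)$ and every $t$ with $\|t\|\le1$,
\[
\err_N(M,P,t)\ \le\ C\alpha+C\max_{1\le j\le J}e^{-j}\,\err_n^{Cjh/N}(\est,P,t).
\]
\end{theorem}

The estimator $M$ is not given the model or any bound on the error of $\est$. The maximum is always at most the error under contamination $2CK/N$. When the contaminated error grows at most polynomially in the amount of contamination, the maximum is comparable to the error under contamination $Ch/N$.

\subsection{Consequences}

The first consequence describes which rate functions are privately achievable in an arbitrary model.

\begin{corollary}[Achievable Rates]\label{cor:rates}
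Let $\theta$ map a model $\cP$ into the unit ball, and let $R:\cP\to[\alpha,\infty)$. Call $R$ \emph{$(n,\eta)$-robustly achievable} if some estimator has $\err_n^\eta(\est,P)\le R(P)$ for all $P\in\cP$.
\begin{enumerate}
\item If an $\eps$-DP estimator on $N$ samples has error at most $R(P)$ at every $P\in\cP$, then $3R$ is $(3N,1/(20N\eps))$-robustly achievable.
\item If $R$ is $(n,\eta)$-robustly achievable with $\eta\le1$, then an $\eps$-DP estimator on $O(n\sqrt K\ln(2K)+K/\eta)$ samples has error $O(R(P))$ at every $P\in\cP$.
\end{enumerate}
\end{corollary}

\begin{proof}
These are Proposition~\ref{prop:converse}(b) and Theorem~\ref{thm:main}, with $N$ large enough that $CJh/N\le\eta$.
\end{proof}

When the functional is defined on all distributions, no robustness has to be assumed. An accurate estimator automatically has the bias given by the modulus.

\begin{corollary}[Uniform Achievability]\label{cor:uniform}
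There are absolute constants $C,c>0$ with the following property. Let $\theta:\Delta(\chi)\to[-1,1]$ be any functional, and let $e_n=\inf_{\est}\sup_Q\err_n(\est,Q)$ be its non-private minimax error. Let $N\ge C$, $\eps\ge C(\ln N)/N$ and $n=\lfloor c\sqrt\eps N/\ln^{3/2}N\rfloor$. Then there is an $\eps$-DP estimator $M$ such that, for every $P$,
\[
\err_N(M,P)\le C\Bigl(\loc_{\lfloor cN/\ln N\rfloor}(P)+e_n+\tfrac1N\Bigr).
\]
At every $P$ for which $\omega(P,2\eta)\le\Lambda\,\omega(P,\eta)$ for all $\eta>0$, the same estimator satisfies this bound with $\loc_{\lfloor cN/\ln\ln N\rfloor}(P)$ and a leading constant depending on $\Lambda$.
\end{corollary}

\begin{proof}
Choose $\est$ with error at most $e_n+1/N$ at every distribution. The triangle inequality gives $\err_n^\eta(\est,P)\le e_n+1/N+\omega(P,\eta)$. Apply Theorem~\ref{thm:main} with $\alpha=1/N$, so that $K=(\ln N)/\eps$ and $h\le2(\ln\ln N)/\eps$. We have $\max_je^{-j}\omega(P,Cjh/N)\le\omega(P,2CK/N)$. Under the doubling condition, the maximum is also at most $\omega(P,Ch/N)\max_je^{-j}\Lambda^{\lceil\log_2j\rceil}$. Proposition~\ref{prop:converse}(a) converts both bounds into local rates.
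\end{proof}

For example, suppose $e_n=O(n^{-a})$ for some $0<a<1$ and $\omega(P,\eta)=\Omega(\eta)$. Up to logarithms, the term $e_n$ is then negligible whenever $\eps\le N^{-(2-2a)/(2-a)}$. The subsample-and-aggregate bound $(N\eps)^{-a}$ never reaches the order $1/(N\eps)$ once $N\eps$ is large. The first two sentences of the proof apply in any dimension, and give \eqref{eq:informal} with $\eps/d$ in place of $\eps$.

\subsection{The Estimator}

Set $k_0=\lceil64h\rceil$ and $k_1=Jk_0\le130K$. We may assume $N>k_1+n$. For a dataset $z$ and $y\in\R^d$, let $\mu(z,y)$ be the least $\rho$ such that $\est$, run on a random ordered $n$-tuple from $z$, lands within $\rho$ of $y$ with probability at least $2/3$. Then
\begin{equation}\label{eq:mu}
\|y-y'\|\le\mu(z,y)+\mu(z,y'),\qquad \mu(z,y')\le\mu(z,y)+\|y-y'\|.
\end{equation}
Say that $S\subseteq[N]$ \emph{supports} $(y,\rho)$ on $x$ if
\[
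\mu(x_{-S'},y)\le e^{|S'|/k_0}\rho\qquad\text{for every }S'\supseteq S\text{ with }|S'|\le k_1 .
\]
Let $s(x;y,\rho)$ be the size of the smallest supporting set. It is at most $k_1+1$.

\begin{lemma}\label{lem:score}
Changing one record of $x$ changes $s(x;y,\rho)$ by at most $1$. If $s(x;y,\rho)+s(x;y',\rho')\le k\le k_1$, then $\|y-y'\|\le e^{k/k_0}(\rho+\rho')$.
\end{lemma}

\begin{proof}
If $x$ and $x'$ differ in record $i$ and $S$ supports $(y,\rho)$ on $x$, then $S\cup\{i\}$ supports it on $x'$. For the second claim, delete the union of the two supporting sets and apply \eqref{eq:mu}.
\end{proof}

Let $\rho_i=2^i\alpha$ for $0\le i\le I=\lceil\log_2(1/\alpha)\rceil$, and let $\mathcal N_i$ be a maximal $\rho_i/2$-separated subset of the unit ball. By volume comparison, a ball of radius $\rho$ contains at most $(1+4\rho/\rho_i)^d$ points of $\mathcal N_i$. Algorithm~\ref{alg} selects a scale and a point together. It favours points that are supported at scale $i$ when no point is easily supported at scale $i-1$.

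\begin{algorithm}[ht]
\caption{The estimator $M$}\label{alg}
\begin{algorithmic}[1]
\Require Dataset $x\in\chi^N$, estimator $\est$, parameters $\eps,\alpha$
\State Let $\sigma_i=\min_{y\in\mathcal N_i}s(x;y,\rho_i)$ for $0\le i\le I$, and let $\sigma_{-1}=\infty$.
\State For $y\in\mathcal N_i$, let $q(i,y)=\max\{s(x;y,\rho_i)-k_0,\ k_0-\sigma_{i-1}\}$.
\State Sample $(i,y)$ with probability proportional to $e^{-\eps q(i,y)/2}$.
\State \Return $y$
\end{algorithmic}
\end{algorithm}

\subsection{Proof of Theorem~\ref{thm:main}}

By Lemma~\ref{lem:score}, $q$ has sensitivity $1$. So $M$ is an exponential mechanism \citep{MT} and is $\eps$-DP.

Fix $P$ and $t$. Let $C_0$ be the constant of Theorem~\ref{thm:deletion} for $\gamma=1/12$, and put
\[
R_j=\err_n^{C_0jk_0/N}(\est,P,t),\qquad \rho_*=e\max_{1\le j\le J}e^{-j}R_j .
\]
Since $k_0\le65h$, it suffices to prove that the error is $O(\alpha+\rho_*)$. The output lies in the unit ball, so we may assume $\rho_*\le1/2$.

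\mypar{The target is supported.}
For each $j\le J$, apply Theorem~\ref{thm:deletion} with $f(u)=\Pr[\|\est(u)-t\|>R_j]$, $k=jk_0$ and $b=3+2\ln j$. Its hypotheses hold because $b\le k\le130K$ and $b=O(\ln(2K))$. We have $F\le1/4$ on the relevant ball. So, except with probability $e^{-3}/j^2$, every $S$ with $|S|\le jk_0$ satisfies $U_f(X_{-S})\le1/3$, and hence $\mu(X_{-S},t)\le R_j$. A union bound shows that with probability at least $0.9$,
\begin{equation}\label{eq:good}
\mu(X_{-S},t)\le e^{|S|/k_0}\rho_*\qquad\text{for all }|S|\le k_1 ,
\end{equation}
where we used $j=\max\{1,\lceil|S|/k_0\rceil\}$. Fix such an $X$. Then $s(X;t,\rho_*)=0$. Rounding $t$ to $\mathcal N_i$ and using \eqref{eq:mu} gives
\begin{equation}\label{eq:sigma}
\sigma_i=0\qquad\text{whenever }\rho_i\ge2\rho_* .
\end{equation}
In particular $\sigma_I=0$. At the least $i$ with $\sigma_i\le k_0$, some point $y$ therefore has $q(i,y)\le0$.

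\mypar{The selected pair has a small score.}
For an integer $j\ge1$, we count the pairs with $q\le jk_0$. They satisfy $s(X;y,\rho_i)\le(j+1)k_0$.

If $2(j+1)\le J$, Lemma~\ref{lem:score} shows that those at scale $i$ are within $2e^{2j+2}\rho_i$ of one another. There are then at most $(1+8e^{2j+2})^d\le e^{7jd}$ of them at that scale. If $2(j+1)>J$, then $K\le4jh$, and we use $|\mathcal N_i|\le(5/\alpha)^d\le e^{3\eps K}\le e^{12j\eps h}$. The number of scales is $I+1\le3\ln(1/\alpha)\le e^{2\eps h}$. In both cases at most $e^{14j\eps h}$ pairs have $q\le jk_0$.

The normalizing constant of the mechanism is at least $1$, and $\eps h\ge1$. Therefore
\[
\Pr[q\ge k_0]\le\sum_{j\ge1}e^{14(j+1)\eps h}\,e^{-\eps jk_0/2}\le\sum_{j\ge1}e^{-4j}<0.1 .
\]

\mypar{A small score implies accuracy.}
Suppose $q(i,y)<k_0$. Then $\sigma_{i-1}>0$, so \eqref{eq:sigma} gives $\rho_i\le\max\{\alpha,4\rho_*\}$. Also $s(X;y,\rho_i)<2k_0\le k_1$. Lemma~\ref{lem:score}, applied to $(y,\rho_i)$ and $(t,\rho_*)$, gives $\|y-t\|\le e^2(\alpha+5\rho_*)$. The total failure probability is below $1/4$. \qed

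\section{Lower Bounds}\label{sec:lower}

Theorem~\ref{thm:main} has two costs: the overhead $\sqrt K\ln(2K)$ and the radius $h/N$. The next theorem shows that the first is optimal up to its logarithm. It also shows that the second is optimal up to a constant, unless the overhead is already of order $h$ and thus linear in $1/\eps$.

\begin{theorem}[Optimality]\label{thm:lower}
For every $B\ge1$ there is $c>0$ with the following property. Fix a norm on $\R^d$ and parameters $\eps\le1$, $\alpha\le c$, $n\ge1/c$, $h'>0$ and $N\ge20h'\ln(1/\alpha)$. Suppose that for every finite $\chi$ and every $\est:\chi^n\to\R^d$ there is an $\eps$-DP estimator $M$ on $N$ samples with
\begin{equation}\label{eq:hyp}
\err_N(M,P,t)\le B\alpha+B\sup_{s\ge0}e^{-s}\,\err_n^{sh'/N}(\est,P,t)\qquad\text{for all $P$ and all $\|t\|\le1$.}
\end{equation}
Then $N\ge cn\sqrt K$ and $\max\{h',N/n\}\ge ch$.
\end{theorem}

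The condition $N\ge20h'\ln(1/\alpha)$ ensures that contamination of constant size contributes only $O(\alpha)$ to \eqref{eq:hyp}.

\subsection{The Hard Instances}

The construction takes a finite set $T$ in the unit ball, an integer $m\ge1$ and a weight $w\in(0,1/2]$. Choose a prime $p>\max\{5N,|T|\}$ and write $T=\{t_v:v\in V\}$ with $V\subseteq\mathbb F_p$. An instance consists of a polynomial $\phi$ over $\mathbb F_p$ of degree at most $N$ with $\phi(0)\in V$, together with polynomials $u_{j,0},u_{j,1}$ of degree at most $N$ such that $u_{j,0}+u_{j,1}=\phi$ for each $j\in[m]$. Its target is $t_{\phi(0)}$. A record from $P_{\phi,u}$ is:
\begin{itemize}
\item with probability $1-w$, an \emph{evaluation} $(z,\phi(z))$ at a uniform nonzero $z\in\mathbb F_p$;
\item with probability $w$, a \emph{share} $(j,a,u_{j,a})$ with $(j,a)$ uniform in $[m]\times\{0,1\}$.
\end{itemize}
The estimator $\est$ forms a candidate $u+u'$ from every pair of records $(j,0,u),(j,1,u')$ in the first half of its sample. It accepts a candidate if at least a third of the records in the second half are evaluations consistent with it. If exactly one polynomial $\psi$ is accepted and $\psi(0)\in V$, it outputs $t_{\psi(0)}$. Otherwise it outputs $0$.

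The next two lemmas are proved in Appendix~\ref{app:lower}.

\begin{lemma}\label{lem:easy}
There is an absolute constant $C_1$ such that if $n\ge C_1\sqrt m/w$, then for every instance with target $t$, the error $\err_n^\eta(\est,P_{\phi,u},t)$ is $0$ for $\eta\le w/10$, at most $\|t\|$ for $\eta\le1/20$, and at most $2$ for all $\eta$.
\end{lemma}

\begin{lemma}\label{lem:hard}
If an $\eps$-DP algorithm on $N$ samples outputs $\phi(0)$ with probability at least $3/4$ on every instance, then $4\eps\min\{Nw,N^2w^2/m\}\ge\ln(|T|/2)$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:lower}}

Suppose $n\ge C_1\sqrt m/w$. Lemma~\ref{lem:easy}, the bound $e^{-N/(20h')}\le\alpha$ and \eqref{eq:hyp} show that on an instance with target $t$, the error of $M$ is at most
\begin{equation}\label{eq:errlb}
3B\alpha+Be^{-Nw/(10h')}\|t\| .
\end{equation}
We take $c$ small enough for the numerical inequalities below.

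For the first claim, let $w=1/2$ and $m=\lfloor(n/2C_1)^2\rfloor$. Let $T$ be a maximal $\sqrt\alpha$-separated subset of the unit ball, so that $|T|\ge\alpha^{-d/2}$. Then \eqref{eq:errlb} is at most $4B\alpha<\sqrt\alpha/2$, and rounding the output of $M$ recovers $\phi(0)$. Lemma~\ref{lem:hard} gives $\eps N^2/m\ge\frac14d\ln(1/\alpha)$, that is, $N=\Omega(n\sqrt K)$.

For the second claim, let $m=1$ and $w=\max\{C_1/n,\ 10\ln(32B)h'/N\}$, which is at most $1/2$. Let $Y$ be a maximal $1/8$-separated subset of a ball of radius $1/4$ whose centre has norm $3/4$. Then $|Y|\ge2^d$. Put
\[
T=\bigl\{4^{-i}y:\ y\in Y,\ i\in\mathbb Z,\ 0\le i\le\tfrac14\log_2(1/\alpha)\bigr\}.
\]
Every $t\in T$ has $\|t\|\ge\sqrt\alpha/2$, and distinct $t,t'\in T$ satisfy $\|t-t'\|\ge\max\{\|t\|,\|t'\|\}/8$. Now \eqref{eq:errlb} is at most $3B\alpha+\|t\|/32<\|t\|/16$. The balls of these radii are disjoint, so $M$ again determines $\phi(0)$. Since $\ln(|T|/2)\ge\eps h/2$, Lemma~\ref{lem:hard} gives $Nw\ge h/8$, as required. \qed

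\begin{thebibliography}{99}\small

\bibitem[Acharya et~al.(2018)]{ASZ} J.~Acharya, Z.~Sun, and H.~Zhang. Differentially private testing of identity and closeness of discrete distributions. In \emph{NeurIPS}, 2018.

\bibitem[Afzali et~al.(2026)]{Afzali} M.~Afzali, H.~Ashtiani, A.~Bie, G.~Kamath, P.~Liu, A.~Mouzakis, and V.~Singhal. Actually, all learnable distribution classes are privately learnable. arXiv:2610.28878, 2026.

\bibitem[Asadi et~al.(2018)]{AAV} A.~Asadi, E.~Abbe, and S.~Verd\'u. Chaining mutual information and tightening generalization bounds. In \emph{NeurIPS}, 2018.

\bibitem[Asi and Duchi(2020)]{AD} H.~Asi and J.~Duchi. Near instance-optimality in differential privacy. arXiv:2005.10630, 2020.

\bibitem[Asi et~al.(2023)]{AUZ} H.~Asi, J.~Ullman, and L.~Zakynthinou. From robustness to privacy and back. In \emph{ICML}, 2023.

\bibitem[Berta et~al.(2023)]{BGK} M.~Berta, L.~Gavalakis, and I.~Kontoyiannis. A third information-theoretic approach to finite de Finetti theorems. arXiv:2304.05360, 2023.

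\bibitem[Blanc et~al.(2022)]{BLMT} G.~Blanc, J.~Lange, A.~Malik, and L.-Y.~Tan. On the power of adaptivity in statistical adversaries. In \emph{COLT}, 2022.

\bibitem[Blanc and Valiant(2025)]{BV} G.~Blanc and G.~Valiant. Adaptive and oblivious statistical adversaries are equivalent. In \emph{STOC}, 2025. arXiv:2410.13548.

\bibitem[Canonne et~al.(2019)]{CKMSU} C.~Canonne, G.~Kamath, A.~McMillan, A.~Smith, and J.~Ullman. The structure of optimal private tests for simple hypotheses. In \emph{STOC}, 2019.

\bibitem[Canonne et~al.(2023)]{CHLLN} C.~Canonne, S.~Hopkins, J.~Li, A.~Liu, and S.~Narayanan. The full landscape of robust mean testing: Sharp separations between oblivious and adaptive contamination. In \emph{FOCS}, 2023.

\bibitem[Chatterjee and Dembo(2016)]{CD} S.~Chatterjee and A.~Dembo. Nonlinear large deviations. \emph{Adv. Math.}, 299, 2016.

\bibitem[Donoho and Liu(1988)]{DL88} D.~Donoho and R.~Liu. The ``automatic'' robustness of minimum distance functionals. \emph{Ann. Statist.}, 16(2), 1988.

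\bibitem[Donoho and Liu(1991)]{DL91} D.~Donoho and R.~Liu. Geometrizing rates of convergence, II. \emph{Ann. Statist.}, 19(2), 1991.

\bibitem[Duchi and Ruan(2018)]{DR} J.~Duchi and F.~Ruan. The right complexity measure in locally private estimation: It is not the Fisher information. arXiv:1806.05756, 2018.

\bibitem[Dwork and Lei(2009)]{DworkLei} C.~Dwork and J.~Lei. Differential privacy and robust statistics. In \emph{STOC}, 2009.

\bibitem[Dwork et~al.(2006)]{DMNS} C.~Dwork, F.~McSherry, K.~Nissim, and A.~Smith. Calibrating noise to sensitivity in private data analysis. In \emph{TCC}, 2006.

\bibitem[Eldan(2018)]{Eldan} R.~Eldan. Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations. \emph{Geom. Funct. Anal.}, 28, 2018.

\bibitem[Fang et~al.(2022)]{FDY} J.~Fang, W.~Dong, and K.~Yi. Shifted inverse: A general mechanism for monotonic functions under user differential privacy. In \emph{CCS}, 2022.

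\bibitem[Fischer and Fortnow(2006)]{FF} E.~Fischer and L.~Fortnow. Tolerant versus intolerant testing for Boolean properties. \emph{Theory of Computing}, 2, 2006.

\bibitem[Hopkins et~al.(2023)]{HKMN} S.~Hopkins, G.~Kamath, M.~Majid, and S.~Narayanan. Robustness implies privacy in statistical estimation. In \emph{STOC}, 2023.

\bibitem[Linder et~al.(2025)]{LRSS} E.~Linder, S.~Raskhodnikova, A.~Smith, and T.~Steinke. Privately evaluating untrusted black-box functions. In \emph{STOC}, 2025.

\bibitem[McMillan et~al.(2022)]{MSU} A.~McMillan, A.~Smith, and J.~Ullman. Instance-optimal differentially private estimation. arXiv:2210.15819, 2022.

\bibitem[McSherry and Talwar(2007)]{MT} F.~McSherry and K.~Talwar. Mechanism design via differential privacy. In \emph{FOCS}, 2007.

\bibitem[Nissim et~al.(2007)]{NRS} K.~Nissim, S.~Raskhodnikova, and A.~Smith. Smooth sensitivity and sampling in private data analysis. In \emph{STOC}, 2007.

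\bibitem[Raghavendra and Tan(2012)]{RT} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{SODA}, 2012.

\bibitem[Rohde and Steinberger(2018)]{RS} A.~Rohde and L.~Steinberger. Geometrizing rates of convergence under local differential privacy constraints. arXiv:1805.01422, 2018.

\bibitem[Smith(2011)]{Smith} A.~Smith. Privacy-preserving statistical estimation with optimal convergence rates. In \emph{STOC}, 2011.

\bibitem[Steinke and Steinke(2025)]{SS} G.~Steinke and T.~Steinke. Privately estimating black-box statistics. arXiv:2510.00322, 2025.

\end{thebibliography}

\appendix

\section{Proofs for Section~\ref{sec:deletion}}\label{app:deletion}

\subsection{Setup}

Symmetrizing $f$ changes neither $F$ nor $U_f$, so assume $f$ is symmetric. The U-statistic of a dataset is the average of the U-statistics of its subsets of any fixed size at least $n$. It therefore suffices to consider $|S|=k$.

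We may also assume that $\chi$ is finite and that $P$ has full support. To see this, choose increasing finite partitions $\pi_l$ of $\chi$ such that $f_l=\E_{P^n}[f\mid\pi_l^n]$ converges to $f$ almost surely, and discard null cells. Then $\max_SU_{f_l}(X_{-S})$ converges almost surely to $\max_SU_f(X_{-S})$. A distribution $Q$ on cells lifts to $\tilde Q=\sum_aQ(a)P(\cdot\mid a)$. The lift has the same total variation distance from $P$, and $\E_{Q^n}f_l=F(\tilde Q)$. So the theorem for every $f_l$ implies it for $f$, by Fatou's lemma.

Let $\beta\in(0,1/15]$ be a constant depending only on $\gamma$, to be chosen at the end. Put
\[
r=k/N,\qquad \lambda=\beta/r,\qquad m=\lfloor N/2\rfloor,\qquad \bar F=\sup\{F(Q):\TV(P,Q)\le1/\lambda\}.
\]
Taking $C_\gamma$ large, we may assume $C_\gamma\ge1/\beta$, $\lambda\ge1$ and $2n\le\beta N$. In particular $N\ge\max\{10,4k,4n\}$.

Suppose that the event $\{\max_SU_f(X_{-S})>\gamma+\bar F\}$ has probability at least $e^{-b}$. \emph{From now on, $X$ is drawn from $P^N$ conditioned on this event}, and $S$ is uniform among the maximizing sets of size $k$. We will show that $\E U_f(X_{-S})\le\gamma+\bar F$, which is a contradiction.

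We write $Qu=\sum_zQ(z)u(z)$, $\|u\|^2=Pu^2$ and $\osc(u)=\max u-\min u$. The symbol $\lesssim$ hides absolute constants.

\subsection{A Finite de Finetti Step}

\begin{lemma}\label{lem:definetti}
There are a finite-valued random variable $\Theta$, a distribution $A$ determined by $\Theta$, and random records $V=(V_1,\dots,V_m)$ such that:
\begin{enumerate}
\item[(a)] $\E\,\KL(A\|P)\le15r$;
\item[(b)] $\E U_f(X_{-S})\le\E F(A)+8n\sqrt k/N$;
\item[(c)] $\KL(\law(V)\|P^m)\le b$, and $\TV(\law(V_i\mid\Theta),A)\le r$ for every $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y=(Y_1,\dots,Y_{N-k})$ list the surviving records in order. The law of $(X,S)$ is invariant under permutations. Hence $S$ is uniform, $Y$ is exchangeable, and $Y$ is independent of $S$.

It follows that $Y_{\le m}$ has the law of $X_{\le m}$ given $S\cap[m]=\emptyset$. This event has probability at least $(1-2k/N)^{N/2}\ge e^{-2k}$. So the law of $Y_{\le m}$ has density at most $e^{2k+b}\le e^{3k}$ with respect to $P^m$.

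Let $A_j=\law(Y_{j+1}\mid Y_{\le j})$ and $d_j=\E\,\KL(A_j\|P)$. By exchangeability $(A_j)$ is a martingale, so
\[
d_{j+i}-d_j=\E\,\KL(A_{j+i}\|A_j)\ge0 .
\]
The chain rule gives $\sum_{j<m}d_j\le3k$. Thus $d_j\le3k/(m-j)\le15r$ for $j\le N/4$. By the pigeonhole principle, there is a multiple $j$ of $n$ with $j+n\le N/4$ and
\[
d_{j+n}-d_j\le15r/\lfloor N/4n\rfloor\le120rn/N .
\]
Take $\Theta=Y_{\le j}$ and $A=A_j$. This gives (a). By the chain rule again,
\[
\E\,\KL\bigl(\law(Y_{j+1},\dots,Y_{j+n}\mid\Theta)\,\big\|\,A^n\bigr)=\sum_{i<n}(d_{j+i}-d_j)\le120n^2k/N^2 .
\]
Since $\E U_f(X_{-S})=\E f(Y_{j+1},\dots,Y_{j+n})$, Pinsker's inequality gives (b).

Let $V$ consist of the last $m$ records of $X$. Its density with respect to $P^m$ is at most $e^b$. At least $N/2-k\ge j$ of the earlier records survive. So, given any value of $S$ under which $V_i$ survives, $V_i$ equals $Y_l$ for some fixed $l>j$, and its law given $\Theta$ is $A$. The record $V_i$ survives with probability $1-r$, independently of $\Theta$. This gives (c).
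\end{proof}

\subsection{Bounded Gradients Do Not Correlate with Sampling Noise}

For a distribution $Q$ of full support, define
\[
G_Q(z)=n\,\E_{Q^{n-1}}f(z,\cdot),\qquad g_Q=G_Q-\lambda\ln(Q/P)-c_Q ,
\]
where the constant $c_Q$ is chosen so that $Pg_Q=0$. Up to an additive constant, $g_Q$ is the gradient of $F(Q)-\lambda\,\KL(Q\|P)$.

In the next two lemmas, $Q$ is a distribution of full support that is determined by $\Theta$ and satisfies
\begin{equation}\label{eq:Q}
\E\,\KL(Q\|P)\le2/\lambda,\qquad \osc(g_Q)\le\lambda .
\end{equation}
Write $g=g_Q$. Conditionally on all the variables above, let $W_1,W_2,\dots$ be i.i.d.\ from $Q$, and put $g_s=\E[g\mid W_{\le s}]$. Each $g_s$ has $Pg_s=0$ and $\osc(g_s)\le\lambda$.

\begin{lemma}\label{lem:estimable}
We have $\E\|g\|^2\lesssim n+\lambda$, and $\E\|g-g_s\|^2\lesssim n^2/s+\lambda$ for every $s\ge2n$.
\end{lemma}

\begin{proof}
Define $D(u)=\inf_{c\in\R}\|\min\{|u-c|,\lambda\}\|$. This quantity is subadditive, and is unchanged by negating $u$ or adding a constant. Let $H^2=\sum_z(\sqrt{P(z)}-\sqrt{Q(z)})^2$, which is at most $\KL(Q\|P)$. Thus $\E[\lambda^2H^2]\le2\lambda$. We use three facts.
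\begin{enumerate}
\item[(i)] If $Pu=0$ and $\osc(u)\le2\lambda$, then $\|u\|\le2D(u)$. Indeed, the optimal $c$ may be taken between $\min u$ and $\max u$, and then $\min\{|u-c|,\lambda\}\ge|u-c|/2$.
\item[(ii)] $D(u)^2\le2\Var_Q(u)+2\lambda^2H^2$, because $P\le2Q+2(\sqrt P-\sqrt Q)^2$ pointwise.
\item[(iii)] $D(\lambda\ln(Q/P))\le3\lambda H$, because $\min\{|\ln x|,1\}\le3|\sqrt x-1|$.
\end{enumerate}

Fix $Q$, and let $f=F(Q)+\sum_{\emptyset\ne L\subseteq[n]}f_{|L|}(x_L)$ be the Hoeffding decomposition under $Q$. Put $v_i=\binom ni\E_{Q^i}f_i^2$, so that $\sum_iv_i=\Var_{Q^n}(f)\le1$. Then $\Var_Q(G_Q)=nv_1\le n$. Together with (i)--(iii), this proves the first bound.

For the second, let $\hat G(z)$ be $n$ times the average of $f(z,W_L)$ over the subsets $L\subseteq[s]$ of size $n-1$. This is a function of $W_{\le s}$ alone. Up to a term that does not depend on $z$,
\[
\hat G(z)-G_Q(z)=n\sum_{i=2}^n\frac{\binom{n-1}{i-1}}{\binom s{i-1}}\sum_{L\subseteq[s],\,|L|=i-1}f_i(z,W_L).
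\]
The summands are orthogonal. Using $\binom{n-1}{i-1}=\frac in\binom ni$ and $s\ge2n$,
\[
\E\bigl[\Var_Q(\hat G-G_Q)\bigm|\Theta\bigr]=n\sum_{i=2}^ni\,\frac{\binom{n-1}{i-1}}{\binom s{i-1}}\,v_i\le n\max_{i\ge2}\,i\,(n/s)^{i-1}\le\frac{2n^2}s .
\]
By (ii) and (iii), $\E D(g-\hat G)^2\lesssim n^2/s+\lambda$. Let $g'$ be a conditionally independent copy of $g$ given $W_{\le s}$. Then $(g',\hat G)$ has the same law as $(g,\hat G)$. By (i) and subadditivity,
\[
2\,\E\|g-g_s\|^2=\E\|g-g'\|^2\le4\,\E D(g-g')^2\le16\,\E D(g-\hat G)^2 . \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:chain}
Let $\xi=n\sqrt k/(\sqrt\beta N)$. Then $\E[Ag]\lesssim\sqrt\beta+\xi\ln(2k)+\sqrt{nb/N}$.
\end{lemma}

\begin{proof}
Note that $\xi=n/\sqrt{\lambda N}$. Let $s_0=\max\{2n,\lceil\lambda b\rceil\}$ and $s_l=2^ls_0$, and let $\ell$ be the least index with $s_\ell\ge\beta N$. Since $b\le k$, we have $s_0\le2\beta N$, and hence $s_\ell\le2\beta N$. Since $s_0\ge\lambda=\beta N/k$, we have $2^\ell\le2k$.

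\mypar{An information bound.}
Write $\bar Vu=\frac1m\sum_iu(V_i)$. For $s\ge s_0$, the chain rule, convexity of relative entropy and \eqref{eq:Q} give
\[
\KL\bigl(\law(V,W_{\le s})\,\|\,P^m\times P^s\bigr)\le b+s\,\E\,\KL(Q\|P)\le3s/\lambda .
\]
Let $u$ be a function determined by $W_{\le s}$, with $Pu=0$ and $|u|\le2\lambda$. Let $0<a\le1/(2\lambda)$. Since $e^x\le1+x+x^2$ for $|x|\le1$,
\begin{equation}\label{eq:mgf}
Pe^{au}\le e^{a^2\|u\|^2}.
\end{equation}
So $\exp(am\bar Vu-a^2m\|u\|^2)$ has expectation at most $1$ under $P^m\times P^s$. The Donsker--Varadhan inequality $\E_\nu\varphi\le\KL(\nu\|\nu')+\ln\E_{\nu'}e^\varphi$ now gives $\E\bar Vu\le a\,\E\|u\|^2+3s/(\lambda am)$. Optimizing over $a\le1/(2\lambda)$ yields
\begin{equation}\label{eq:info}
\E\bar Vu\lesssim\sqrt{\frac{s\,\E\|u\|^2}{\lambda N}}+\frac sN .
\end{equation}

\mypar{Chaining.}
Given $\Theta$, the sequence $W$ is independent of $V$. So Lemma~\ref{lem:definetti}(c) gives $\E[Ag_{s_\ell}]\le\E\bar Vg_{s_\ell}+\lambda r$. As $\lambda r=\beta$,
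\[
\E[Ag]\le\beta+\E\bar Vg_{s_0}+\sum_{l=1}^\ell\E\bar V(g_{s_l}-g_{s_{l-1}})+\E[A(g-g_{s_\ell})].
\]
We bound the terms using Lemma~\ref{lem:estimable}. First, $\E\|g_{s_0}\|^2\le\E\|g\|^2\lesssim n+\lambda$ and $s_0\lesssim n+\lambda b$. By \eqref{eq:info},
\[
\E\bar Vg_{s_0}\lesssim\sqrt{\frac{ns_0}{\lambda N}}+\sqrt{\frac{s_0}N}\lesssim\xi+\sqrt{\frac{nb}N}+\sqrt\beta .
\]
Next, $\E\|g_{s_l}-g_{s_{l-1}}\|^2\le\E\|g-g_{s_{l-1}}\|^2\lesssim n^2/s_l+\lambda$. By \eqref{eq:info}, the $l$th summand is $\lesssim\xi+\sqrt{s_l/N}$. The sum over $l$ is therefore $\lesssim\ell\xi+\sqrt\beta$.

Finally, let $u=g-g_{s_\ell}$. For each outcome, \eqref{eq:mgf} and the Donsker--Varadhan inequality give $Au\le a\|u\|^2+\KL(A\|P)/a$. Taking expectations, using Lemma~\ref{lem:definetti}(a) and optimizing over $a\le1/(2\lambda)$,
\[
\E[Au]\lesssim\sqrt{r\Bigl(\frac{n^2}{\beta N}+\lambda\Bigr)}+\lambda r\lesssim\xi+\sqrt\beta . \qedhere
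\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:deletion}}

Define
\[
\Phi(Q)=F(Q)-\lambda\,\KL(Q\|P),\qquad \Psi(\nu)=\max_Q\bigl\{\Phi(Q)-\lambda\,\TV(Q,\nu)\bigr\}.
\]
The envelope $\Psi$ is $\lambda$-Lipschitz in total variation and satisfies $\Psi\ge\Phi$. When $\nu=P$, the objective is negative for $\TV(Q,P)>1/\lambda$. Hence, by Lemma~\ref{lem:definetti}(a),
\begin{equation}\label{eq:ends}
\Psi(P)\le\bar F,\qquad \E F(A)\le\E\Psi(A)+15\beta .
\end{equation}

For $\tau\in[0,1]$, let $\nu_\tau=P+\tau(A-P)$, and let $Q_\tau$ be a maximizer in the definition of $\Psi(\nu_\tau)$. We check that $Q_\tau$ satisfies \eqref{eq:Q}.

It has full support, because $-x\ln x$ has infinite slope at $0$ while $F$ and $\TV$ are Lipschitz. Moving a small mass $a$ from one point of $\chi$ to another changes $\TV(\cdot,\nu_\tau)$ by at most $a$. Optimality therefore gives $\osc(g_{Q_\tau})\le\lambda$. Also $\Phi(Q_\tau)\ge\Psi(\nu_\tau)\ge\Phi(\nu_\tau)$, so
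\[
\lambda\,\KL(Q_\tau\|P)\le1+\lambda\,\KL(\nu_\tau\|P)\le1+\lambda\,\KL(A\|P).
\]
The expectation of the right side is at most $1+15\beta\le2$.

Now fix $\tau\in(0,1)$. For all sufficiently small $|a|$, the vector $Q_\tau+a(A-P)$ is a distribution, and
\[
\Psi(\nu_{\tau+a})\ge\Phi\bigl(Q_\tau+a(A-P)\bigr)-\lambda\,\TV(Q_\tau,\nu_\tau),
\]
with equality at $a=0$. So wherever the Lipschitz function $\tau\mapsto\Psi(\nu_\tau)$ is differentiable, its derivative is $(A-P)g_{Q_\tau}=Ag_{Q_\tau}$. Since $\Theta$ takes finitely many values,
\[
\E\Psi(A)-\Psi(P)=\int_0^1\E[Ag_{Q_\tau}]\,d\tau .
\]
Lemma~\ref{lem:chain} bounds the integrand. Combining it with \eqref{eq:ends} and Lemma~\ref{lem:definetti}(b) gives
\[
\E U_f(X_{-S})-\bar F\ \lesssim\ \sqrt\beta+\frac{n\sqrt k\ln(2k)}{\sqrt\beta\,N}+\sqrt{\frac{nb}N}.
\]
Choose $\beta$ to be a small multiple of $\gamma^2$, and then choose $C_\gamma$ large. The difference is then at most $\gamma$, which is the desired contradiction. \qed

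\section{Proofs for Section~\ref{sec:lower}}\label{app:lower}

\subsection{Proof of Lemma~\ref{lem:easy}}

The output lies in the unit ball, so the error is always at most $2$.

Suppose $\TV(Q,P_{\phi,u})\le1/20$. A record from $Q$ is an evaluation consistent with $\phi$ with probability at least $0.45$. Any other polynomial of degree at most $N$ agrees with $\phi$ on at most $N\le(p-1)/5$ points, so the corresponding probability for it is at most $1/4$. There are at most $n^2$ candidates, and they are independent of the second half of the sample. By Hoeffding's inequality and a union bound, for large $C_1$ the following holds with probability at least $7/8$: $\phi$ passes the check, and every other candidate fails it. The output is then $t$ if $\phi$ is a candidate, and $0$ otherwise.

Now suppose $\TV(Q,P_{\phi,u})\le w/10$. Call $j\in[m]$ good if both of its shares have $Q$-probability at least $w/(4m)$. Each other index contributes at least $w/(4m)$ to the total variation distance, so at least $0.6m$ indices are good.

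Consider a Poisson number of records with mean $n/4$. This number exceeds $n/2$ with probability at most $1/16$ when $C_1$ is large. Put $x=nw/(16m)$. In the Poisson sample, each good index has both of its shares present independently, with probability at least $(1-e^{-x})^2$. For an absolute constant $c'>0$, the probability that this happens for no good index is at most
\[
\bigl(1-(1-e^{-x})^2\bigr)^{0.6m}\le\exp\bigl(-c'm\min\{x,x^2\}\bigr).
\]
This is at most $1/16$ for large $C_1$, because $mx\ge C_1/16$ and $mx^2\ge C_1^2/256$. So $\phi$ is a candidate with probability at least $7/8$, and the output is $t$ with probability at least $3/4$. \qed

\subsection{Proof of Lemma~\ref{lem:hard}}

Draw $v$ uniformly from $V$, draw $\phi$ uniformly subject to $\phi(0)=v$, and draw $u$ uniformly subject to its constraints. Let $X\sim P_{\phi,u}^N$. Form $X'$ by substituting a fixed record for every share whose index $j$ occurred in an earlier share. The number $Z$ of substitutions has expectation at most $\kappa=\min\{Nw,N^2w^2/m\}$.

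The dataset $X'$ is independent of $v$. Indeed, it contains at most one share for each index, and these shares are uniform and independent of $\phi$. It also contains the values of $\phi$ at no more than $N$ distinct nonzero points, and these values are uniform given $\phi(0)$.

So on input $X'$, any algorithm outputs $v$ with probability at most $1/|T|$. By Markov's inequality and group privacy,
\[
\tfrac34\le\Pr[Z>4\kappa]+\frac{e^{4\eps\kappa}}{|T|}\le\tfrac14+\frac{e^{4\eps\kappa}}{|T|}.
\]
Rearranging gives $4\eps\kappa\ge\ln(|T|/2)$. \qed

\end{document}
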